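# The gluing construction for $J$-holomorphic cycles in dimension 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be a compact $J$-holomorphic cycle, with arbitrary singularities, in an almost complex $4$-manifold. We assume that its components are normally generic and that its multiple part satisfies a positivity condition. We show that near $Z$ the space of all $J$-holomorphic cycles is a topological manifold of the expected dimension, that this manifold varies trivially with $J$, and that the singular cycles have codimension at least $2$ in it. In particular, for generic $J$ on any closed $4$-manifold, the reduced curves form a topological manifold. No integrability is assumed near the singular points.

AMS 32Q65, 53D45, 57N60

## 1. Introduction and statement of the results

Let $(V,J)$ be a smooth almost complex manifold of dimension $4$. A *$J$-curve* is the image of a simple $J$-holomorphic map $f:\Sigma\to V$, with $\Sigma$ closed and connected. A *$J$-cycle* is a finite sum $Z=\sum m_iC_i$ of distinct $J$-curves with positive integer multiplicities. We set $Z_{\rm red}=\sum C_i$, and call $Z$ *singular* unless it is reduced and embedded. In the homology class $A$, the expected complex dimension is
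$$d(A)=\tfrac12(A.A+c_1.A).$$
Given a smooth family $(J_s)_{s\in\mathbf R^k}$ with $J_0=J$, we denote by $\mathcal Z$ the space of pairs $(s,Z)$ where $Z$ is a $J_s$-cycle. Convergence of cycles means Hausdorff convergence of the supports together with weak convergence of the currents.

Curves of a given genus are described by a Fredholm equation. The problem, singled out by Sikorav in [Sik, 2.3], is to understand how these strata are assembled. He solved it at nodal curves. Call a curve *normally generic* if its normal operator $D^N$, defined in [IS] on $N=f^*TV/\overline{df(T\Sigma)}$, is onto.

**Theorem 0** [Sik]. *Let $Z$ be a connected reduced cycle whose only singularities are nodes and whose components are normally generic. Then the space of stable curves is locally homeomorphic to $\mathbf C^{d(A)}$ at $Z$, and is locally a product when $J$ varies.*

At worse singularities, the limiting stable maps have constant or multiply covered components, and are usually obstructed. This happens already for one cusp, as noted at the end of [Sik]. Shevchishin [Sh] and Siebert–Tian [ST2] studied smoothings of singular curves and of certain multiple curves, after making $J$ integrable near the singular points. For general $J$, the equation satisfied by the Weierstrass polynomial of a cycle is not differentiable (compare [ST1]). For primitive sphere classes on rational surfaces, Zhang [Z] identified the cycle space by intersection theory.

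We allow arbitrary singularities and arbitrary $J$. On the multiple part we impose the condition

$(*)$ *for every cycle $Y$ with $0<Y\le Z-Z_{\rm red}$, one has $c_1.Y>0$ and $c_1.Y+Y.(Z-Y)>0$.*

It is empty if $Z$ is reduced. It holds if every multiple component has $c_1>0$ and is not an exceptional sphere, since such a component has nonnegative square by adjunction. It passes to nearby cycles, because their multiple parts are homologous to subcycles of $Z-Z_{\rm red}$.

**Theorem 1.** *Let $Z$ be a $J$-cycle in the class $A$ which satisfies $(*)$ and whose components are normally generic. Then for every family $(J_s)$ there is a local homeomorphism*
$$(\mathcal Z,(0,Z))\to(\mathbf C^{d(A)}\times\mathbf R^k,0)$$
*commuting with the projections to $\mathbf R^k$. In each fibre, the singular cycles form a closed set of topological dimension at most $2d(A)-2$.*

Such a closed set is nowhere dense and disconnects no connected open set. Thus $Z$ can be smoothed for the given $J$, and any two sufficiently close smoothings are joined by a path of embedded $J$-curves.

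The genericity assumption can be weakened. Let $g_i$ be the genus of $\Sigma_i$ and $R_i$ the divisor of zeros of $df_i$. Twisting as in [Sik, §6], we let $D^{N_i}$ act on $N_i(R_i)$, which has degree $c_1.C_i+2g_i-2$. We call $Z$ *weakly generic for $(J_s)$* if the direct sum of these operators, together with the variation of $s$, is onto. The real index is $2\nu(Z)+k$, where
$$\nu(Z)=\sum_i(c_1.C_i+g_i-1).$$

**Theorem 1'.** *Let $Z$ satisfy $(*)$ and be weakly generic for $(J_s)$, with $2\nu(Z)+k\ge2$. Then near $(0,Z)$ the space $\mathcal Z$ is a topological manifold of dimension $n=2d(A)+k$, in which the singular cycles have dimension at most $n-2$. If $Z$ is weakly generic for $J$ alone and $\nu(Z)\ge1$, all the conclusions of Theorem 1 hold.*

An operator $\overline\partial+a$ on a line bundle of degree $>2g-2$ is onto ([G], [HLS]). This gives the

**Corollary 1.** *Assume that every component of $Z$ has $c_1>0$ and that no exceptional sphere is multiple. If all components are rational with $c_1=1$, assume also that they are immersed. Then the conclusions of Theorem 1 hold, with no assumption on $J$.*

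Variations of $J$ span the cokernel of the normal operators, and for generic $J$ all curves are normally generic [MS]. Hence the

**Corollary 2.** *(i) If $V$ is closed and $J$ is generic, the $J$-cycles in the class $A$ which satisfy $(*)$ form a topological manifold of dimension $2d(A)$. So do the reduced ones.*

*(ii) For any $J$, near a cycle satisfying $(*)$, the space of $J$-cycles is the zero set of a continuous map $\mathbf R^{2d(A)+k}\to\mathbf R^k$, whose other fibres are the local cycle spaces of nearby structures.*

As an application, we treat del Pezzo surfaces, in any genus, in Zhang's question on nonlinear linear systems [Z, §1].

**Theorem 2.** *Let $V$ be a del Pezzo surface of degree at least $2$, $\omega$ an anticanonical Kähler form, and $A\ne0$ a nef class. For every $J$ tamed by $\omega$, the space of $J$-cycles in the class $A$ is homeomorphic to $\mathbf{CP}^{d(A)}$.*

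**Organization of the paper.** In section 2 we describe cycles as sections of symmetric products, as in [ST1] and [DS].

In section 3 we approximate their equation by smooth ones, whose linearizations have uniformly bounded right inverses.

In section 4 we compare the resulting smooth moduli spaces with a space of holomorphic divisors.

In section 5 we obtain in the limit a cell-like map from a manifold onto a neighbourhood in $\mathcal Z$, and prove Theorems 1 and 1'. The recognition of a manifold from the levels of a fibration is inspired by Lytchak–Nagano [LN].

In section 6 we prove Theorem 2.

## 2. Cycles as multisections

### 2.1. The similarity principle

Let $g$ be a function on a disc, either of class $W^{1,2}$, or bounded and locally $W^{1,2}$ off a finite set. Assume
$$|\overline\partial g-\mu\,\partial g|\le\Lambda|g|,\qquad|\mu|\le\mu_*<1,\quad\Lambda\in L^p,\ p>2.$$
Then $g=e^S\,h\circ\psi$, where $h$ is holomorphic, $\psi$ is a quasiconformal homeomorphism with coefficient $\mu$, and $S$ is bounded in some $W^{1,q}$, $q>2$, in terms of $\mu_*,p,\|\Lambda\|_p$ (see [AIM]). We shall use two consequences.

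(S1) On a closed surface, such a section of a line bundle of negative degree is zero.

(S2) If $|g|\le C$ and $g$ has no zero, then $1+\log^+(1/|g|)$ varies by a bounded factor on a smaller disc (Harnack).

### 2.2. A foliated neighbourhood

Around each singular point of $Z_{\rm red}$ choose coordinates $(z,w)$ in a bidisc, such that the discs $z=\text{const}$ are $J$-holomorphic, $w$ is holomorphic on them, and no branch is tangent to them. After rescaling, $Z$ avoids $\{|w|\ge1/2\}$ and is transverse to the discs except at the origin. We call these bidiscs the *boxes*.

Let $\Sigma^\circ$ be $Z_{\rm red}$ minus the parts $\{|z|<1/2\}$ of the boxes. It has a tubular neighbourhood, the *tube*, parameterized by a disc bundle in a Hermitian line bundle $E$. We require that its fibres be $J$-holomorphic, and that over $1/2\le|z|\le1$ it be given by translating $w$. To get it, take such a parameterization which is only complex linear to first order, and correct each small fibre by the implicit function theorem as in [T1, §5]. This does not change the fibres which are already holomorphic.

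The construction depends smoothly on $J$. Transporting $J_s$ by diffeomorphisms, we may assume that it is the same for all small $s$. We call all these discs *leaves*.

We give $\Sigma^\circ$ a conformal metric and $E$ a unitary connection $\nabla=\partial+\overline\partial$, both standard in the boxes. The $(1,0)$-forms of $J_s$ are spanned by $dz+\mu\,d\bar z$ and $\nabla w-b\,d\bar z$, with $|\mu|\le\mu_*<1$. So a graph is $J_s$-holomorphic if and only if
$$\overline\partial w-\mu(w)\,\partial w=b(w).\tag1$$
We omit the dependence on $z$ and $s$.

### 2.3. Multisections

A cycle near $Z$ meets each leaf in $m$ points $w_1,\dots,w_m$, where $m$ depends on the chart. The power sums $\sigma(w)=(\sum_iw_i^r)_{1\le r\le m}$ identify ${\rm Sym}^m\mathbf C$ with $\mathbf C^m$. A *multisection* $y$ is a collection of continuous sections of these symmetric products, one for each chart, which define the same points on the overlaps. We only consider multisections uniformly close to $Z$.

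The distance between pairs $(s,y)$ is given by $|s|$ and the $L^2$-norm of the power sums. On equicontinuous sets it defines the uniform topology.

For all the multisections that we shall meet, off finitely many leaves the *sheets* $w_i$ are smooth, and any two are disjoint or identical. They form a punctured surface $\hat y$, in which a multiple component is repeated. Integrals are taken over $\hat y$, for the metric pulled back from the base. The punctures have zero capacity, so they do not contribute to Stokes' formula for $L^2$ one-forms. If $\varphi=(\varphi_i)\in W^{1,2}(\hat y)$, then $(\sum|\varphi_i|^2)^{1/2}$ is $W^{1,2}$ on each chart. Therefore, uniformly in $y$,
$$\|\varphi\|_q\le C\sqrt q\,\|\varphi\|_{1,2}\qquad(q\ge2).\tag2$$

A *test function* is a function
$$\theta(s,y)={\rm Re}\int_{\hat y}\psi\,w+(\text{linear form in }s).$$
Here $\psi$ is a smooth $E^{-1}$-valued $2$-form of $z$, supported in finitely many small product sets, each of which meets $Z_{\rm red}$ in a single graph. If these sets meet the support of a nearby cycle $Z'$ in a single graph instead, we speak of a test function *adapted to $Z'$*.

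## 3. A smooth approximation of the equation

### 3.1. Collapsing the clusters

We shall make the coefficients of (1) constant on clusters of very close sheets. The transition must be very slow, in order to keep control of the linearization.

**Lemma.** *For $\lambda$ large there are smooth maps $\pi=\pi_\lambda:\mathbf C^m\to\mathbf C^m$, piecewise smooth in $\lambda$ and equivariant under permutations and rigid motions, and real symmetric matrices $0\le\Pi_\lambda(w)\le1$, with the following properties as $\lambda\to\infty$.*

*(a) $|\pi(w)-w|+|\partial_\lambda\pi|\le2^{-\lambda}$ and $|\pi_i-\pi_j|\le C|w_i-w_j|$. Groups of points more than $2^{-\lambda}$ apart are moved independently.*

*(b) Group the points of a configuration into clusters of equal points. Near this configuration, $\pi_i$ is the same for all $i$ in a cluster, and depends only on the barycentres of the clusters.*

*(c) $d\pi=\Pi+o(1)$. The rows of $\Pi$ have sum $1$, and $\Pi_{ij}=0$ if $|w_i-w_j|>2^{-\lambda}$.*

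*(d) If the numbers $1+\log^+(1/|w_i-w_j|)$ change by bounded factors, $\Pi$ changes by $o(1)$.*

**Proof.** It suffices to treat integer $\lambda$ and interpolate linearly. Set $r_\lambda=\exp(-e^{2\lambda^2})$ and $\eta=r_\lambda^2$.

The first step is a local form of sum-of-norms clustering [P]. Let $F(r)$ be nondecreasing, equal to $r$ for $r\le r_\lambda/4$ and constant for $r\ge r_\lambda/2$, with $F'\le1$ and $|F''|\le C/r_\lambda$. Let $x(w)$ minimize
$$\tfrac12|x-w|^2+\eta\sum_{i<j}F(|x_i-x_j|).$$
This function is $(1-o(1))$-convex, so $x(w)$ is $2$-Lipschitz. Also $|x-w|\le C\eta$. If $x_i\ne x_j$, subtracting the optimality conditions for $i$ and $j$ and pairing with $x_i-x_j$ gives
$$(1-o(1))|x_i-x_j|+2\eta F'(|x_i-x_j|)\le|w_i-w_j|.$$
Thus $x_i=x_j$ when $|w_i-w_j|\le2\eta$. In this region $x$ depends on $w_i,w_j$ only through their sum, since we can minimize under the constraint $x_i=x_j$.

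Let $\pi^0$ be $x$ convolved in each variable with a radial bump function of radius $\eta/2$. It satisfies (b) and $|\pi^0_i-\pi^0_j|\le C|w_i-w_j|$. Moreover $1-d\pi^0$ takes values in the vectors which have sum zero on each component of the graph with edges $\{|w_i-w_j|\le r_\lambda\}$.

Next set $\gamma(r)=\lambda\,\chi(\lambda^{-2}\log\log(1/r))$, where $\chi$ increases from $0$ on $(-\infty,1]$ to $1$ on $[2,\infty)$. Then $\gamma=\lambda$ on $[0,r_\lambda]$, $\gamma$ extends by zero beyond $\exp(-e^{\lambda^2})$, and $r\gamma'(r)=O(1/\lambda)$. Let $L(x)$ be the graph Laplacian with weights $\gamma(|x_i-x_j|)$, and $T(x)=x+L(x)x$. We have $dT=1+L+o(1)$, so $T$ is a diffeomorphism. Pairing with $x_i-x_j$ as above, we get
$$\tfrac12|x_i-x_j|\le|T_i-T_j|\le C\lambda|x_i-x_j|.$$

We take $\pi=T^{-1}\circ\pi^0$ and $\Pi=(1+L(w))^{-1}$. Neither $\pi^0$ nor $T$ changes the weights by more than $o(1)$, and $\Pi=O(\lambda^{-1/2})$ on the vectors of sum zero just described. This proves (c). The other properties follow from the definitions. ∎

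### 3.2. The approximate equation

We replace (1) by
$$f_i(w):=\overline\partial w_i-\mu(\pi_i(w))\,\partial w_i-b(\pi_i(w))=0.\tag3$$
Near any point, ${\rm Sym}^m\mathbf C$ is the product of the symmetric products of the clusters $I$. By (b), the coefficients are smooth functions $\mu_I,b_I$ on this product. For the power sums $p_r$ of a cluster, (3) reads
$$\overline\partial p_r-\mu_I\,\partial p_r=r\,b_I\,p_{r-1}.$$
So (3) is a smooth elliptic system $\mathcal F(s,y)=0$, with $\mathcal F(s,\sigma(w))=d\sigma(f(w))$. By (a), it is the same in overlapping charts. Since the interiors of the charts cover $Z$, it is Fredholm on the Banach manifold of $W^{1,p}$ multisections, with smooth kernel and cokernel. We denote by $M_\lambda$ its set of solutions.

Locally on each cluster, choose a coordinate $\zeta$ with Beltrami coefficient $\mu_I$, a solution $w_0$ of $\overline\partial w-\mu_I\partial w=b_I$, and a nonvanishing solution $\mathbf e$ of the homogeneous equation. The power sums of $(w_i-w_0)/\mathbf e$ are holomorphic in $\zeta$. So solutions have sheets and components as holomorphic curves do.

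For section 4 we allow the coefficients to depend on $t\in[0,1]$, and $b$ to depend on $\lambda$, under the following assumptions.

- $\mu$ is smooth with $|\mu|\le\mu_*$, and $b$ is smooth for finite $\lambda$. The derivative $\partial_sb$ is smooth and independent of $\lambda$.
- $|b|+|d_wb|\le\ell(z)$ for a fixed $\ell\in L^p$, $p>2$, $\ell\ge1$.
- $b$ is equal to a fixed $b_\infty$ outside neighbourhoods which shrink to finitely many leaves.
- We work near a continuous family $Z_t$ of solutions for $s=0$, $\lambda=\infty$, which satisfy $(*)$.

Here $\pi_\infty={\rm Id}$. The value $\lambda=\infty$ is allowed in 3.3 and 3.4 for $J_s$-cycles and for the $Z_t$.

### 3.3. A priori bounds

**Lemma.** *For solutions of (3), $\Lambda=\ell+\sum|\nabla w_i|$ is bounded in $L^p$ for some $p>2$. The number of leaves on which distinct sheets meet is bounded.*

**Proof.** By (3), $|dw_i|^2\le C({\rm Jac}\,w_i+\ell^2)$. Since the $w_i$ are bounded, Stokes' formula with a cutoff bounds their energy. The isoperimetric inequality, applied over a suitable circle of radius between $r$ and $2r$, then gives
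$$\int_{\Delta_r}\Lambda^2\le C\Big(\frac1r\int_{\Delta_{2r}}\Lambda\Big)^2+C\int_{\Delta_{2r}}\ell^2.$$
Gehring's lemma [Gi, ch. V] yields the first assertion.

The product $\prod_{j\ne i}(w_i-w_j)$ over the distinct sheets is a section of $\mathcal O(y_{\rm red})\otimes E^{-1}$ on the normalization. Here $\mathcal O(Y)$ denotes the line bundle defined by the Weierstrass polynomials of $Y$. The zeros of this section are positive and its degree is bounded, which gives the second assertion. ∎

Take a sequence of solutions with $\lambda\to\infty$. After extraction it converges uniformly, and the exceptional leaves converge to a finite set. Away from this set, the surfaces $\hat y$ are identified with a fixed covering $\hat y_\infty$, on which the sheets converge weakly in $W^{1,p}$.

For the coefficients of $J_s$, the limit solves (1) and has finite area. It is thus a $J_s$-cycle, by removal of singularities. It also follows that near $Z$ the topology of $\mathcal Z$ is that of 2.3.

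### 3.4. The uniform estimate

Write $\mu_i=\mu(\pi_i)$ and $B_i=d_w\mu(\pi_i)(\cdot)\,\partial w_i+d_wb(\pi_i)$. The linearization of $f$ and its adjoint are
$$(\mathcal D\xi)_i=\overline\partial\xi_i-\mu_i\partial\xi_i-B_i(d\pi\,\xi)_i,$$
$$(\mathcal D^*\varphi)_i=-\overline\partial\varphi_i+\partial(\mu_i\varphi_i)-(d\pi^TB^T\varphi)_i.$$
We have $|B_i|+|\nabla\mu_i|\le C\Lambda$. The section $\varphi$ is an $E^{-1}$-valued multiple of $dz$, that is, a section of the canonical bundle $K_V$. We set
$$\mathcal D^\dagger\varphi=(\mathcal D^*\varphi,\langle\varphi,\partial_sf\rangle)\in L^2\oplus\mathbf R^k.$$

At $Z_t$ itself, we consider $\mathcal D^\dagger$ on $W^{1,2}$ sections over the normalization. By Riemann–Roch it has index $-2\nu-k$. The Serre dual of $N_i(R_i)$ is $f_i^*K_V$, and off a finite set $\mathcal D$ and $D^{N_i}$ linearize the same equation. So *a cycle is weakly generic exactly when $\mathcal D^\dagger$ is injective*.

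We say that test functions $\theta=(\theta_1,\dots,\theta_l)$ are *regular* at $Z_t$ if $\mathcal D^\dagger\varphi=a\cdot d\theta$ with $a\in\mathbf R^l$ implies $\varphi=0$ and $a=0$. By unique continuation, adapted test functions span the cokernel of $\mathcal D^\dagger$. Thus a weakly generic cycle has regular systems for every $l\le2\nu+k$.

**Proposition.** *Let $\theta$ be regular at $Z_{t_0}$. For $\lambda$ large and all solutions $(t,s,y)$ near $(t_0,0,Z_{t_0})$, one has*
$$\|\varphi\|_{1,2}+|a|\le C\,\|\mathcal D^\dagger\varphi-a\cdot d\theta\|_2,\qquad\varphi\in W^{1,2}(\hat y).\tag4$$
*The neighbourhood and the constant do not depend on $\lambda$.*

**Proof.** By Stokes' formula, $\|\partial\varphi\|_2^2-\|\overline\partial\varphi\|_2^2=O(\|\varphi\|_2^2)$. With $1/p+1/q=1/2$, this gives
$$\|\varphi\|_{1,2}\le C(\|\mathcal D^*\varphi\|_2+\|\Lambda\|_p\|\varphi\|_q).\tag5$$
If the proposition fails, there is a sequence with $\lambda\to\infty$ and $(t,s,y)\to(t_0,0,Z_{t_0})$, along which the left side of (4) is $1$ and the norm on the right tends to $0$. Extract limits $\hat y_\infty$, $\varphi_\infty\in W^{1,2}$ and $a_\infty$. By (2) and Rellich's theorem, the convergence of $\varphi$ is strong in $L^q$. By (5), $(\varphi_\infty,a_\infty)\ne0$.

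By (a), the differences $w_i-w_j$ satisfy the inequality of 2.1. Away from the exceptional leaves they vanish identically or nowhere. By (S2), (c) and (d), after extraction $d\pi$ converges to a *locally constant* symmetric matrix $\Pi$. It couples only sheets with the same limit, and these have the same $\mu_i$ and $B_i$. The limit equations are
$$-\overline\partial\varphi_\infty+\partial(\mu\varphi_\infty)-\Pi B^T\varphi_\infty=a_\infty\cdot\psi,\qquad\langle\varphi_\infty,\partial_sf\rangle=a_\infty\cdot\partial_s\theta.$$

The rows of $\Pi$ have sum $1$. So the average $\bar\varphi$ of $\varphi_\infty$ over coincident sheets solves $\mathcal D^\dagger\bar\varphi=a_\infty\cdot d\theta$ on $Z_{t_0}$. Hence $a_\infty=0$, and $\varphi_\infty=0$ over the components of multiplicity one.

Over a multiple component, decompose $\varphi_\infty$ along the eigenspaces of $\Pi$. Each part satisfies the inequality of 2.1 on each sheet separately. It is a section of $K_V$ on a branched covering of that component, where $K_V$ has negative degree by $(*)$. So it vanishes by (S1), a contradiction. ∎

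Taking $\lambda=\infty$, we see that regularity is an open condition.

### 3.5. Surjectivity and bounded right inverse

**Proposition.** *In the situation of 3.4, for finite $\lambda$, the differential of $(\mathcal F,\theta)$ is onto. Moreover, let $\eta\in L^2(\hat y)$ satisfy $|\langle\eta,\varphi\rangle|\le\kappa\|\varphi\|_{1,2}$ for all $\varphi$, and let $a\in\mathbf R^l$. Then there is $(\dot s,\xi)$ such that*
$$d\mathcal F(\dot s,d\sigma\,\xi)=d\sigma\,\eta,\qquad d\theta(\dot s,\xi)=a,\qquad|\dot s|+\|\xi\|_2\le C(\kappa+|a|).$$

**Proof.** A covector on ${\rm Sym}^m\mathbf C$ is $\sum\Phi(w_i)\,dw_i$ for a unique polynomial $\Phi$ of degree $<m$. For a smooth field of covectors, $\varphi_i=\Phi(w_i)$ lies in $W^{1,2}(\hat y)$. So the second assertion, in the weak sense, follows from (4) and Hahn–Banach. If $d\sigma\,\eta$ is smooth, so is $d\sigma\,\xi$, by ellipticity.

Let $(\Phi,a)$ lie in the cokernel. By (4), $a=0$ and $\Phi$ vanishes on all sheets. Let $Y'=\sum r_CC$ be the largest subcycle of $y$ whose Weierstrass polynomial divides $\Phi$. The quotient $\Phi_1$ has continuous coefficients. Suppose that $Y=y-Y'\ne0$. Since $Y\le y-y_{\rm red}$, condition $(*)$ gives a component $C$ of $Y$ with $c_1.C+Y'.C>0$.

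On the cluster of $C$, take as coordinates the barycentre and the centred power sums $q_2,q_3,\dots$. They satisfy $\overline\partial q_r=\mu_I\partial q_r$, and at $q=0$ these linearized equations are decoupled from all the others. The $q_{r+1}$-component of the covector is $\Phi^{(r)}(w_C)/(r+1)!$. Thus $\Phi^{(r_C)}(w_C)$ satisfies the inequality of 2.1.

Dividing by differences of sheets, we see that $\Phi_1(w_C)$ also satisfies it. This is a bounded nonzero section of $K_V\otimes\mathcal O(-Y')$ on the normalization of $C$, which contradicts (S1). Hence $Y=0$ and $\Phi=0$. ∎

## 4. Comparison with an integrable structure

Fix $x=(s',Z')\in\mathcal Z$ near $(0,Z)$, and a system $\theta$ of $l$ test functions, regular at $x$. We translate so that $s'=0$ and $\theta(x)=0$.

**Proposition.** *There is a pointed smooth manifold $(M,x_1)$ of dimension $n-l$, and for large integers $\lambda$ there are diffeomorphisms $h_\lambda$ from open subsets of $M_\lambda\cap\{\theta=0\}$ to open subsets of $M$, such that:*

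*(i) the domain contains all points within a fixed distance of $x$, and the image contains a fixed neighbourhood of $x_1$;*

*(ii) for any sequence $x_\lambda$ with $\lambda\to\infty$, one has $x_\lambda\to x$ if and only if $h_\lambda(x_\lambda)\to x_1$.*

We deform $Z'$ to a holomorphic cycle without changing the orders of contact of its sheets. We then show that this deformation drags the nearby solutions along.

### 4.1. Straightening the cycle

Let $u_j$ be the distinct sheets of $Z'$. Call *special* the singular points of $Z'_{\rm red}$ and its tangencies with the leaves. Here $\mu,b$ are taken at $s=0$.

**Lemma.** *There are multisections $Z_t$, with sheets $u_j^t=u_j+tv_j$ and the multiplicities of $Z'$, where $v_j=0$ outside small neighbourhoods of the special points. There are smooth coefficients $\mu^1,b^1$, constant along the leaves near $Z_1$, for which $Z_1$ solves (1). Set*
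$$\mu^t=(1-t)\mu+t\mu^1,\qquad b^t=(1-t)b+tb^1,$$
$$e_j=\overline\partial u^t_j-\mu^t(u_j^t)\partial u_j^t-b^t(u_j^t).$$
*Then for some $\ell\in L^p$, $p>2$, and with a dot denoting $d/dt$,*
$$|v_i-v_j|\le C|u^t_i-u^t_j|,\qquad|\nabla u^t_j|+|\nabla v_j|+|e_j|+|\dot e_j|\le\ell,$$
$$|e_i-e_j|+|\dot e_i-\dot e_j|\le\ell\,|u^t_i-u^t_j|.$$

**Proof.** Let $(0,w^0)$ be a special point, $\mu^0$ the value of $\mu$ there, and $\zeta=z+\mu^0\bar z$. In the coordinate $\zeta$ the Beltrami coefficient vanishes at the point. On each branch, $\zeta$ is a power of a local parameter up to higher order terms. So for a suitable integer $N$ the sheets through the point are functions of $\tau=\zeta^{1/N}$, with
$$|u_j-w^0|\le C|\tau|,\qquad|\nabla u_j|\le C|\zeta|^{1/N-1}.$$

In the coordinate $\tau$, a difference $u_i-u_j$ satisfies the inequality of 2.1, with $\Lambda$ bounded and with a Lipschitz Beltrami coefficient vanishing at $0$. The homeomorphism $\psi$ is then $C^{1,\alpha}$, and can be taken tangent to the identity. Therefore
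$$u_i-u_j=\tau^{a_{ij}}G_{ij},\qquad G_{ij}(0)\ne0,$$
where $a_{ij}$ is a positive integer and $\nabla G_{ij}\in L^p$ for some $p>2$. After decreasing $p$, this also holds in the coordinate $z$.

Put $a_{jj}=\infty$. For each $a$, the condition $a_{ij}\ge a$ is an equivalence relation. Let $c_j^a$ be the mean of $\lim_{\tau\to0}(u_j-u_i)/\tau^a$ over the $i$ equivalent to $j$, and set $P_j=w^0+\sum_{a\ge1}c_j^a\tau^a$. These polynomials are permuted by the monodromy as the $u_j$ are. Moreover $P_i-P_j$ has the same leading term as $u_i-u_j$.

Let $\mathbf e$ solve $\overline\partial\mathbf e=\mu^0\partial\mathbf e$ with $\mathbf e(0)=1$. Let $v_j$ be $\mathbf eP_j-u_j$ times a cutoff function of $z$, with support so small that $|v_i-v_j|\le\frac12|u_i-u_j|$. Near the point take $\mu^1=\mu^0$ and $b^1=0$. Along the rest of $Z_1$, extend $\mu^1$ and define $b^1$ by (1). Extend both constantly along the leaves near $Z_1$, then arbitrarily with $|\mu^1|\le\mu_*$.

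Only the last inequality needs checking. We have $g=u_i^t-u_j^t=\tau^{a_{ij}}G^t$, with $G^t$ affine in $t$, of class $W^{1,p}$ and bounded away from zero. Also $\mu^t(u_i^t)-\mu^0$ and its $t$-derivative are $O(|\tau|)$. So $\overline\partial g-\mu^t(u^t_i)\partial g$ and its $t$-derivative are bounded by
$$C|g|\,(|\nabla G^0|+|\nabla G^1|+|\zeta|^{1/N-1}).$$
The other terms in $e_i-e_j$ and $\dot e_i-\dot e_j$ are $O(|g|\,|\zeta|^{1/N-1})$. ∎

### 4.2. The path of equations

From now on we write $u_j$ for $u_j^t$. We extend data from the sheets by inverse-square (Shepard) interpolation. Fix a small $r_0$, and let $\varkappa(r)$ be $r^{-2}$ cut off between $r_0$ and $2r_0$. For $w$ within $r_0$ of $Z_t$, set
$$g_j=w-u_j,\qquad\delta=\Big(\sum_j\varkappa(|g_j|)\Big)^{-1/2},\qquad\chi_j=\delta^2\varkappa(|g_j|).$$
Then $\delta$ is comparable to $\min|g_j|$, $\sum\chi_j=1$ and $\chi_j|g_j|\le\delta$. The functions $\chi_j$ and $\delta^2$ are smooth off the special leaves. If $|c_i-c_j|\le K|u_i-u_j|$, then for any derivation $X$,
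$$\Big|\sum_j(X\chi_j)c_j\Big|=\Big|\sum_{i,j}\delta^2\chi_i\,X\varkappa(|g_j|)\,(c_j-c_i)\Big|\le CK\delta\sum_j\frac{|Xg_j|}{|g_j|}.\tag6$$
Here and below, only indices with $|g_j|\le2r_0$ occur.

In particular $v=\sum\chi_jv_j$ is Lipschitz in $w$, and $\sum\chi_je_j$ and $\sum\chi_j\dot e_j$ are $C\ell$-Lipschitz. From now on $X$ denotes $\partial_t$ plus the derivative along $v$. It satisfies
$$|Xg_j|\le C|g_j|,\qquad|X\delta|\le C\delta.\tag7$$

We now restore the dependence of $\mu,b$ on $s$. We consider (3) with the coefficients
$$\mu^t\qquad\text{and}\qquad b^t+\vartheta_\lambda\sum_j\chi_je_j+\sum_\alpha s_\alpha\beta_\alpha.$$
The cutoff $\vartheta_\lambda$ vanishes near the special leaves and is $1$ outside shrinking neighbourhoods of them. The $s_\alpha$ are new parameters, which we include in $s$. The $\beta_\alpha$ are smooth, supported where $Z_t=Z'$, and constant along the leaves near $Z'$.

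By unique continuation, for each $t$ finitely many $\beta_\alpha$ make $\mathcal D^\dagger$ injective at $Z_t$. By 3.4 and compactness, finitely many suffice for all $t$.

We may assume that $\theta$ is adapted to $Z'$. Indeed, choose adapted functions which vanish at $x$ and have the same classes in the cokernel. The linear interpolation stays regular. By 3.5, its zero levels are carried by a flow of speed at most $C\,{\rm dist}(\cdot,x)$, which changes this distance by a bounded factor.

Set $\theta^0=(\theta,(s_\alpha))$. Choose a finite-dimensional space of adapted test functions, normalized to vanish at $x$, which spans the cokernel of $\mathcal D^\dagger$ for all $t$. These cokernels have constant dimension. So, by 3.4, the kernels of the projections onto them vary continuously. Thus $\theta^0$ extends to a smooth path $\theta^t$, regular at $Z_t$.

Let $M_{t,\lambda}$ be the manifold of solutions near $(0,Z_t)$ with $\theta^t=0$. Since $e_j=0$ for $t=0$, we have $M_{0,\lambda}=M_\lambda\cap\{\theta=0\}$.

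For $t=1$ the coefficients are constant along the leaves near $Z_1$. So near $x_1=(0,Z_1)$ the manifold $M=M_{1,\lambda}$ does not depend on $\lambda$. The structure given by $\mu^1,b^1$ is integrable near $Z_1$, with the local coordinates of 3.2. The linearized equation is the Dolbeault resolution of the sheaf of polynomials modulo the Weierstrass polynomial, which is $\mathcal O_{Z_1}(Z_1)$. By Riemann–Roch its Euler characteristic is $d(A)$. Hence $\dim M=n-l$.

### 4.3. The error estimate

For $(s,y)\in M_{t,\lambda}$ set
$$H=|s|^2+\int_{\hat y}\delta(\pi_i(w))^2+\varepsilon_\lambda^2,\qquad\rho=H^{1/2}.$$
Here $\varepsilon_\lambda\to0$ is chosen larger than $2^{-\lambda}$, than $\|(1-\vartheta_\lambda)\ell\|_2$ and than the $o(1)$ in (c). By (b) and dominated convergence, $H$ is a $C^1$ function of $(t,s,y)$.

Moving the sheets with velocity $v(w_i)$ produces the error $\eta=\partial_tf+\mathcal D(v(w))$.

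**Lemma.** *For $\rho$ small, $|\langle\eta,\varphi\rangle|\le C\rho\log(1/\rho)\,\|\varphi\|_{1,2}$.*

**Proof.** Write $\delta=\delta(w_i)$, $g_{ij}=w_i-u_j$ and $G_i=\delta\sum_j|\nabla g_{ij}|/|g_{ij}|$, with $G_i=0$ where $\delta=0$. Note that $\|\delta\|_2\le C\rho$.

By (c), $(d\pi\,v(w))_i=v(\pi_i)+O(\varepsilon_\lambda)$. By (6), $|\nabla(v(w_i))|\le C\Lambda$. So, up to terms of $L^2$-norm $O(\rho)$, we may replace $\pi$ by the identity, $\vartheta_\lambda$ by $1$ and $s$ by $0$. Then $\eta_i$ becomes
$$(\overline\partial-\mu^t(w_i)\partial)(v(w_i))-(X\mu^t)(w_i)\,\partial w_i-X\Big(b^t+\sum\chi_je_j\Big)(w_i).$$
On the other hand, differentiating the definition of $e_j$ gives
$$(\overline\partial-\mu^t(u_j)\partial)v_j-(X\mu^t)(u_j)\,\partial u_j-(Xb^t)(u_j)-\dot e_j=0.$$
Multiply this by $\chi_j(w_i)$, sum over $j$ and subtract. By (6), (7) and $\chi_j|g_{ij}|\le\delta$, what remains is $O(\delta\ell+G_i)$.

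The term $\delta\ell$ contributes at most $\|\delta\|_2\|\ell\|_p\|\varphi\|_q\le C\rho\|\varphi\|_{1,2}$. To treat $G_i$, we first prove that $g=g_{ij}$ satisfies
$$\int_{|g|\le r}|\nabla g|^2\le Cr^2\qquad(r\ge\rho).\tag8$$
We may assume $2r<r_0$. Let $h(x)$ be equal to $x^2/r^2$ on $[0,r]$, nondecreasing with $h'\le C/r$ on $[r,2r]$, constant up to $r_0$, and cut off between $r_0$ and $2r_0$. Apply Stokes' formula on $\hat y$ to the one-form
$$\sum_jh(|g_{ij}|)\,{\rm Im}(\bar g_{ij}\nabla g_{ij})/|g_{ij}|^2.$$
Since the energy is bounded, we get
$$\sum_j\int_{|g|\le2r}\frac{h'(|g|)}{|g|}\,(|\partial g|^2-|\overline\partial g|^2)=O(1).$$
Subtracting the equations of $w_i$ and $u_j$ shows that on this region $|\overline\partial g|\le\mu_*|\partial g|$, up to a term of $L^2$-norm $O(r+\rho)$. This proves (8).

On $\{|g|\le\rho\}$ we use $\delta\le|g|$. By (8), the contribution of this region is $O(\rho\|\varphi\|_2)$. On $\{|g|>\rho\}$, summing (8) over dyadic values of $r$ gives $\|\nabla g/g\|_2^2\le C\log(1/\rho)$. Since $\delta$ is bounded, Hölder's inequality and (2) with $q=\log(1/\rho)$ give
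$$\|\delta\varphi\|_2\le C\rho^{1-2/q}\sqrt q\,\|\varphi\|_{1,2}\le C\rho\sqrt{\log(1/\rho)}\,\|\varphi\|_{1,2}.$$
The lemma follows by Cauchy–Schwarz. ∎

### 4.4. End of the proof of the proposition

Since $\theta^t$ is adapted, $\dot\theta^t$ and $d\theta^t(v(w))$ are $O(\rho)$. By 3.5 and 4.3, the manifold $\bigcup_tM_{t,\lambda}$ has at each point a tangent vector
$$(1,\dot s,d\sigma(v(w)+\xi)),\qquad|\dot s|+\|\xi\|_2\le C\rho\log(1/\rho).$$
By (7), this vector satisfies $|dH|<CH\log(1/H)$. A partition of unity gives a smooth vector field with $dt=1$ and the same inequality. Along its trajectories,
$$\Big|\frac d{dt}\log\log\frac1H\Big|\le C,$$
with $C$ independent of $\lambda$.

Only finitely many multisections are supported on $Z_t$, and we work in a neighbourhood which contains only $Z_t$. By 3.3, as $\lambda\to\infty$, $H$ tends to $0$ if and only if the distance to $(0,Z_t)$ does. So a trajectory which starts at either end with $H$ small stays in a compact set and reaches the other end. The time-one map $h_\lambda$ has properties (i) and (ii). ∎

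## 5. Proof of Theorems 1 and 1'

In this section $Z$ satisfies $(*)$ and is weakly generic for $(J_s)$. By 3.4, the same holds for nearby cycles.

### 5.1. Dimension of the strata

**Lemma.** *Near $(0,Z)$, the space $\mathcal Z$ has dimension at most $n$, and the singular cycles form a closed set of dimension at most $n-2$.*

**Proof.** Near an embedded reduced cycle, all cycles are single graphs and form a smooth $n$-manifold.

Let $Z'$ be singular. Let $\kappa$ be its total ramification and $\delta'$ the number of virtual double points of $Z'_{\rm red}$. By [MW], $\kappa\le\delta'$, with equality only if all singularities are ordinary cusps. By adjunction, $d(Z'_{\rm red})=\nu(Z')+\delta'$.

We have $d(Z'_{\rm red})\le d(A)$. Indeed, if $Z'_{\rm red}\le W<Z'$, condition $(*)$ gives a component $C$ of $Z'-W$ with $c_1.C+W.C\ge1$, and then $d(W+C)\ge d(W)$. If $\delta'=0$ the inequality is strict, since there is a multiple component, and by $(*)$ it has $c_1.C>0$ and $C.C\ge0$.

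By [IS], the deformations of the normalization of $Z'$ embed locally in the kernel of the linearized equation modulo reparameterization. This kernel is an extension of the kernel of the normal operator, with parameters, by $\mathbf C^\kappa$. Its dimension is therefore at most $2\nu(Z')+k+2\kappa$. This is at most $n-2$ unless $\kappa=\delta'>0$.

In the remaining case, the directions of $\mathbf C^\kappa$ are $(\tau^2,\tau^3+\epsilon\tau)$, and they remove the cusps to first order. So the deformations which keep all the cusps have dimension at most $2\nu(Z')+k\le n-2$.

Stratify by the genera, the multiplicities and $\kappa$. The singular cycles are then a countable union of compact sets of dimension at most $n-2$. We conclude by the sum theorem of dimension theory. ∎

### 5.2. A cell-like resolution

A nonempty compact subset $K$ of a manifold is *cell-like* if it contracts in each of its neighbourhoods. A proper map is cell-like if all its fibres are. We say that $K$ satisfies the *loop condition* if each neighbourhood $W$ contains a smaller one $W'$, such that any two points of $W'\setminus K$ are joined in $W\setminus K$ and any loop of $W'\setminus K$ contracts in $W\setminus K$.

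**Proposition.** *Let $\theta$ be a system of $l$ test functions, regular at $(0,Z)$. There are an open neighbourhood $\mathcal U$ of $(0,Z)$ in $\mathcal Z$, a smooth $n$-manifold $\mathcal N$ and a cell-like map $c:\mathcal N\to\mathcal U$, such that $\theta\circ c$ is a submersion. If $n-l\ge3$, each fibre of $c$ satisfies the loop condition in its level of $\theta\circ c$.*

**Proof.** We have $\|\partial_\lambda f\|_2\le C2^{-\lambda}$. Consider the lift of $\partial_\lambda$ to $\bigcup M_\lambda$ which preserves $\theta$ and has least norm. By 3.5 it is smooth (piecewise in $\lambda$) and has norm $O(2^{-\lambda})$. Its flow up to $\lambda=\infty$ defines continuous maps $c_\lambda$ from the part of $M_\lambda$ near $(0,Z)$ to $\mathcal Z$. They preserve $\theta$ and move points by $O(2^{-\lambda})$.

For $\mathcal U$ small and $\lambda$ large, $c_\lambda$ is proper over $\mathcal U$, and the flow identifies all the maps $c_\lambda:c_\lambda^{-1}(\mathcal U)\to\mathcal U$. This defines $c:\mathcal N\to\mathcal U$.

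Let $x\in\mathcal U$, and take $h_\lambda$ from section 4. Since $c_\lambda h_\lambda^{-1}(x_1)\to x$, the proper map $c$ is onto.

Let $W$ be a neighbourhood of $x$ in its level. By (ii), there are a ball $O\subset M$ around $x_1$ and a neighbourhood $W'$ of $x$ such that, for all large $\lambda$,
$$c_\lambda^{-1}(W')\subset h_\lambda^{-1}(O)\subset c_\lambda^{-1}(W).$$
So $c^{-1}(x)$ is cell-like.

Again by (ii), for $\lambda$ large $h_\lambda$ sends a given compact subset of $c^{-1}(W'\setminus x)$ outside a fixed smaller ball $O'$. In turn, $h_\lambda^{-1}(O\setminus O')$ misses $c_\lambda^{-1}(x)$ for $\lambda$ large. The shell $O\setminus O'$ is simply connected if $n-l\ge3$, which gives the loop condition. ∎

### 5.3. Recognition

We use the following theorems. Let $c:P\to Q$ be a cell-like map from an $m$-manifold onto a finite-dimensional metric space.

(T1) $Q$ is an ANR, and $c$ is a homotopy equivalence over each open set [La].

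(T2) $Q$ is an $m$-manifold if $m\le2$ (Moore, see [D]). It is one also if $m\ge5$ and any two maps of the $2$-disc to $Q$ can be approximated by maps with disjoint images [E].

(T3) If $Q$ is a manifold and $m\ne3$, then $c$ is a limit of homeomorphisms in the fine topology ([Sie], [Q], [D]).

(T4) A cell-like set in $P$ is a decreasing intersection of cells if $m\le2$, or if $m\ge4$ and it satisfies the loop condition ([D], [F]). Collapsing it then gives a space homeomorphic to $P$.

(T5) Consider an open map from a finite-dimensional compact ANR onto a ball. If its fibres are closed $m$-manifolds and are locally contractible uniformly, it is a fibre bundle. This is [LN, Theorems 4.5 and 4.8], after Ungar, Dyer–Hamstrom and Chapman–Ferry.

Return to 5.2, and write $\mathcal N_u$ and $\mathcal U_u$ for the levels of $\theta\circ c$ and $\theta$. A compact subset of $\mathcal N_u$ has a product neighbourhood in $\mathcal N$. With (T1), this shows that $\theta$ is open on $\mathcal U$ and that its levels are locally contractible, uniformly on compact sets.

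**Lemma 1.** *If the $\mathcal U_u$ are manifolds of dimension $m\ne3$, then $\theta$ is locally the projection of a product.*

**Proof.** Let $x\in\mathcal U$. By (T4), $c^{-1}(x)$ has a product neighbourhood $\mathbf R^m\times B$, with $B$ a closed ball. Take a compact neighbourhood $L$ of $x$ whose preimage lies in its interior. Let $Q$ be obtained from $S^m\times B$ by collapsing the fibres of $c$ over $L$.

By (T3) applied over $\mathcal U_u\setminus L$, the quotient of $\mathcal N_u$ by the fibres over $L$ is homeomorphic to $\mathcal U_u$. So the fibres of $Q\to B$ are closed manifolds. They are locally contractible uniformly, as above. By (T5), $Q\to B$ is a bundle, and it contains the interior of $L$ as an open set. ∎

**Lemma 2.** *If $l=2$, then $\mathcal U$ is a manifold.*

**Proof.** For $n\le4$ this follows from (T2) and Lemma 1. Let $n\ge5$, and let $\alpha,\alpha'$ be maps of the disc to $\mathcal U$. Lift $\alpha'$ approximately to $\mathcal N$ and perturb it there, so that $\theta\circ\alpha'$ has finite fibres. Its image $T$ then meets each level in a finite set. We shall move $\alpha$ off $T$, keeping $\theta\circ\alpha$ fixed.

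For a point $a$ of the disc, let $G_i(a)$ be the set of points of $\mathcal N_{\theta\alpha(a)}$ whose image is outside $T$ and at distance $<\epsilon_i$ from $\alpha(a)$. By the loop condition, removing a finite set from an open subset of a level changes neither $\pi_0$ nor $\pi_1$. So, given $\epsilon_2$, we can choose $\epsilon_0<\epsilon_1<\epsilon_2$ such that for all $a$:

- $G_0(a)$ is nonempty;
- any two points of $G_0(a)$ are joined in $G_1(a)$;
- loops of $G_1(a)$ contract in $G_2(a)$.

Since $\theta\circ c$ is a submersion and $T$ is closed, a compact family in $G_i(a)$ can be moved to $G_i(a')$ for $a'$ near $a$.

Take a fine subdivision of the disc, with a section of $G_0$ over each face. Along each edge, join the two sections by paths in $G_1$, which vary continuously except at finitely many points. At these points and at the vertices, the mismatch is a loop in a single $G_1(a)$, which we fill in $G_2(a)$. Thickening the edges and these points, we obtain a continuous section of $G_2$. Its image under $c$ misses $T$ and is $\epsilon_2$-close to $\alpha$. We conclude by (T2). ∎

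**Lemma 3.** *If $n$ is even and $\mathcal U\setminus\{x\}$ is a manifold, so is $\mathcal U$.*

**Proof.** By (T2) we may assume $n\ge4$. Take $l=0$. By (T3) over $\mathcal U\setminus\{x\}$, the space $\mathcal U$ is homeomorphic to $\mathcal N/c^{-1}(x)$. This is a manifold by (T4). ∎

### 5.4. End of the proofs

If $2\nu+k\ge2$, there is a regular system with $l=2$. Lemma 2 and 5.1 then give the first part of Theorem 1'.

Assume that $Z$ is weakly generic for $J$ alone. Then $\theta=s$ is regular, and its levels are the spaces of $J_s$-cycles. If $\nu(Z)\ge1$, this system can be completed by two more functions. So nearby cycles are weakly generic for $J_s$ alone and have $\nu\ge1$. The levels are thus manifolds of even dimension, and Lemma 1 gives the product structure. With 5.1 applied to each level, this proves Theorem 1', and Theorem 1 when $\nu(Z)\ge1$.

There remains Theorem 1 when $\nu(Z)=0$. The operators $D^{N_i}$ are onto, with index $2\nu(C_i)-2\deg R_i$. So the $f_i$ are immersions, and each has a unique deformation for each small $s$.

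Consider a sequence of components $C$ of cycles converging to $Z$, with $\nu(C)=0$, and a limiting stable map. If its component $v$ has genus $g_v$ and $n_v$ nodal points, then
$$0=\nu(C)=\sum_v\,(c_1.v+g_v-1+n_v/2).$$
A constant component gives a positive term, by stability. A multiple cover lies over a multiple component of $Z$, and gives a positive term by $(*)$. Any other component gives $n_v/2$. So the limit is one of the $f_i$.

It follows that each level contains at most one cycle near $Z$ with $\nu=0$. The level is a manifold away from this cycle by Theorem 1', hence everywhere by Lemma 3. Lemma 1 finishes the proof. ∎

## 6. Del Pezzo surfaces: proof of Theorem 2

Let $J$ be tamed by $\omega$. Every $J$-curve $C$ has $c_1.C>0$. If $c_1.C=1$, the Hodge index theorem gives $C.C\le1/2$. By adjunction, $C$ is then an embedded exceptional sphere.

All other curves have $C.C\ge0$, so $A.C\ge0$ by the Hodge index theorem. This inequality also holds for exceptional spheres, whose classes are effective for the complex structure by Riemann–Roch.

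Let us check $(*)$ for a cycle $Z$ in the class $A$. For $0<Y\le Z$, set $L=A+c_1$ and $W=L-Y$. Then $L.Y>0$ and $L.W>0$. If $Y.W\le0$, both $Y.Y$ and $W.W$ exceed $|Y.W|$, which contradicts $b^+=1$. So $Y.W>0$, as required.

Thus Theorem 1 or Theorem 1' applies to every cycle. Join $J$ to the complex structure by a path of tame structures. The space of cycles in the class $A$ over this path is compact [G], so it is a fibre bundle by (T5). For the complex structure the fibre is the linear system $|A|$, which is $\mathbf{CP}^{d(A)}$ by Kodaira vanishing. ∎

**Comments.** Some condition on the multiple components is necessary. A double exceptional sphere has $d(A)=-1$. For tori with $c_1=0$, embedded tori can bifurcate from a double torus in a generic one-parameter family [T2], and $\mathcal Z$ is not a manifold there.

We have not removed the immersion hypothesis in Corollary 1. Without it, 5.2 still shows that the cycle space is locally a cell-like image of a manifold. Finally, we do not claim that the homeomorphism of Theorem 1 preserves the types of singularities.

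## References

[AIM] K. Astala, T. Iwaniec and G. Martin, *Elliptic partial differential equations and quasiconformal mappings in the plane*, Princeton Univ. Press, 2009.

[D] R. Daverman, *Decompositions of manifolds*, Academic Press, 1986.

[DS] S. Donaldson and I. Smith, *Lefschetz pencils and the canonical class for symplectic four-manifolds*, Topology **42** (2003), 743–785.

[E] R. Edwards, *Approximating certain cell-like maps by homeomorphisms*, arXiv:1607.08270; also in [D].

[F] M. Freedman, *The topology of four-dimensional manifolds*, J. Diff. Geom. **17** (1982), 357–453.

[G] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. **82** (1985), 307–347.

[Gi] M. Giaquinta, *Multiple integrals in the calculus of variations and nonlinear elliptic systems*, Princeton Univ. Press, 1983.

[HLS] H. Hofer, V. Lizan and J.-C. Sikorav, *On genericity for holomorphic curves in four-dimensional almost-complex manifolds*, J. Geom. Anal. **7** (1997), 149–159.

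[IS] S. Ivashkovich and V. Shevchishin, *Structure of the moduli space in a neighborhood of a cusp-curve and meromorphic hulls*, Invent. Math. **136** (1999), 571–602.

[La] R. Lacher, *Cell-like mappings and their generalizations*, Bull. Amer. Math. Soc. **83** (1977), 495–552.

[LN] A. Lytchak and K. Nagano, *Topological regularity of spaces with an upper curvature bound*, J. Eur. Math. Soc. **24** (2022); arXiv:1809.06183.

[MS] D. McDuff and D. Salamon, *$J$-holomorphic curves and symplectic topology*, Amer. Math. Soc., 2004.

[MW] M. Micallef and B. White, *The structure of branch points in minimal surfaces and in pseudoholomorphic curves*, Ann. of Math. **141** (1995), 35–85.

[P] K. Pelckmans, J. De Brabanter, J. Suykens and B. De Moor, *Convex clustering shrinkage*, PASCAL Workshop on Statistics and Optimization of Clustering, 2005.

[Q] F. Quinn, *Ends of maps III: dimensions 4 and 5*, J. Diff. Geom. **17** (1982), 503–521.

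[Sh] V. Shevchishin, *Pseudoholomorphic curves and the symplectic isotopy problem*, arXiv:math/0010262.

[Sie] L. Siebenmann, *Approximating cellular maps by homeomorphisms*, Topology **11** (1972), 271–294.

[Sik] J.-C. Sikorav, *The gluing construction for normally generic $J$-holomorphic curves*, preprint, 2001; Fields Inst. Commun. **35** (2003).

[ST1] B. Siebert and G. Tian, *Weierstrass polynomials and plane pseudo-holomorphic curves*, Chinese Ann. Math. Ser. B **23** (2002), 1–10.

[ST2] B. Siebert and G. Tian, *On the holomorphicity of genus two Lefschetz fibrations*, Ann. of Math. **161** (2005), 959–1020.

[T1] C. Taubes, *SW ⇒ Gr: from the Seiberg–Witten equations to pseudo-holomorphic curves*, J. Amer. Math. Soc. **9** (1996), 845–918.

[T2] C. Taubes, *Counting pseudo-holomorphic submanifolds in dimension 4*, J. Diff. Geom. **44** (1996), 818–893.

[Z] W. Zhang, *Moduli space of $J$-holomorphic subvarieties*, arXiv:1601.07855.
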